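\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Smooth linearization of integrable systems]{Smooth linearization of integrable systems at nondegenerate singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zung's conjecture that a $C^\infty$ integrable system of any type $(p,q)$ is smoothly geometrically linearizable near every nondegenerate singular point. No hyperbolicity is assumed. The linearization holds near a whole nondegenerate compact orbit, and it depends smoothly on parameters. An orbital version holds for singular foliations. As an application we give a complete proof of Eliasson's normal form theorem at fixed points of every Williamson type.
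\end{abstract}

\maketitle

\section{Introduction}

Smooth means $C^\infty$. An \emph{integrable system of type $(p,q)$} on a manifold of dimension $n=p+q$ consists of commuting vector fields $X_1,\dots,X_p$ and common first integrals $F_1,\dots,F_q$, such that $X_1\wedge\dots\wedge X_p$ and
\[
\Omega=dF_1\wedge\dots\wedge dF_q
\]
are nonzero almost everywhere. (If $q=0$, then $\Omega=1$.) For $\xi\in\R^p$ put $X_\xi=\sum\xi_jX_j$. At a point $o$ let $\fg_0=\{\xi: X_\xi(o)=0\}$, let $r=p-\dim\fg_0$ be the dimension of the orbit, and let $V$ be the normal space to the orbit. The algebra $\fg_0$ acts linearly on $V$. We call $o$ \emph{nondegenerate} if
\begin{itemize}
\item[(N1)] no nonzero element of $\fg_0$ acts nilpotently on $V$;
\item[(N2)] the Taylor series of $\Omega$ at $o$ is not zero.
\end{itemize}
Zung's definition \cite{Z1} asks that the linear parts on $V$ be independent and semisimple, and that the lowest order terms of the $F_j$ be independent. It implies (N1) and (N2).

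A \emph{linear model} is a manifold $(\T^r\times V)/\Gamma$ with vector fields $Y_\xi$ depending linearly on $\xi\in\R^p=\R^r\oplus\fg_0$, of the following form. The summand $\R^r$ generates the translations of $\T^r$. The summand $\fg_0$ acts on $V$ by commuting semisimple linear fields. The finite abelian group $\Gamma$ acts freely on $\T^r$ by translations, acts linearly on $V$, and preserves every $Y_\xi$.

\begin{main}\label{A}
Let $o$ be a nondegenerate point of a smooth integrable system.
\begin{enumerate}
\item There are smooth coordinates in $\R^r\times V$, centred at $o$, in which
\begin{equation}\label{nf}
X_i=\sum_j f_{ij}Y_j,\qquad Y_kf_{ij}=0\ \text{ for all }i,j,k,\qquad (f_{ij}(o))=I .
\end{equation}
Here the $Y_\xi$ are the constant fields on $\R^r$ for $\xi\in\R^r$, and the linear parts on $V$ for $\xi\in\fg_0$. These linear parts are semisimple.
\item If the orbit of $o$ is compact, then a neighbourhood of it is diffeomorphic to a neighbourhood of the zero section of a linear model, in such a way that \eqref{nf} holds.
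\end{enumerate}
\end{main}

Part (1) is Conjecture 5.1 of \cite{Z1}, restated in \cite{Z2}.

\subsection*{Previous results}
Zung \cite{Z1} proved part (1) for analytic and formal systems. For smooth systems it was known in the following cases.
\begin{itemize}
\item Type $(n,0)$, by Zung \cite{Z1}.
\item Type $(1,n-1)$, by Zung \cite{Z3}, with an extra hypothesis when $n>2$: if the eigenvalue $0$ has multiplicity $k$, then $k$ of the first integrals have independent differentials at $o$. He conjectured that this hypothesis is redundant. Theorem \ref{A} proves that conjecture too.
\item Weakly hyperbolic systems, by Jiang \cite{Ji}, using a theorem of Chaperon \cite{Ch1}. Weak hyperbolicity means that no $p$ of the real parts of the weights have $0$ in their convex hull. It excludes all zero and purely imaginary weights. For $p\ge2$ it also excludes pairs of opposite weights.
\item Liouville integrable Hamiltonian systems, where it is contained in Eliasson's theorem \cite{El}, discussed below. Miranda and Zung \cite{MZ} extended that theorem to compact orbits.
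\end{itemize}

\subsection*{Further results}
The main step of the proof uses only involutivity, so it also linearizes singular foliations.

\begin{main}\label{B}
Let $X_1,\dots,X_p$ be smooth vector fields vanishing at $0\in\R^{p+q}$, with $[X_i,X_j]=\sum_k c_{ij}^kX_k$ for smooth functions $c_{ij}^k$. Assume that their linear parts $Y_j$ commute and satisfy \textup{(N1)}, and that there are $q$ common first integrals satisfying \textup{(N2)}. Then in suitable smooth coordinates near $0$ the $X_j$ and the $Y_j$ generate the same $C^\infty$-module.
\end{main}

We also get the smooth form of the analytic rigidity theorem of \cite{Z1}.

\begin{maincor}\label{Cr}
Let $(X^t,F^t)$ be a smooth family of integrable systems, and let $o$ be nondegenerate for $t=0$. Then for small $t$ the conclusions $X^t_i=\sum_j f^t_{ij}Y_j$ and $Y_kf^t_{ij}=0$ of Theorem \ref{A} hold with one fixed model. The diffeomorphism and the invertible matrix $f^t$ depend smoothly on $t$. In particular, nondegenerate fixed points and compact orbits persist.
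\end{maincor}

\begin{maincor}[Eliasson's theorem]\label{D}
Let $H_1,\dots,H_p$ be smooth Poisson commuting functions on a symplectic $2p$-manifold. Let $o$ be a common critical point at which their quadratic parts $G_j$ span a Cartan subalgebra of $\mathfrak{sp}(2p,\R)$. Then there are Darboux coordinates at $o$ in which $\{H_i,G_j\}=0$ for all $i,j$.
\end{maincor}

This statement is due to Eliasson \cite{El}. Detailed proofs are available for one degree of freedom \cite{CV}, the elliptic case \cite{El} and the four-dimensional focus-focus case \cite{VW,Ch2}; for mixed types see \cite{Mi}. Kudryavtseva and Oshemkov \cite[\S1.2]{KO} remark that it is not clear whether the literature contains a complete proof for all types. Our proof does not distinguish between the types.

Condition (N2) cannot be dropped. The field $x(1+xy)\partial_x-y\partial_y$ has, near $0$, the smooth first integral $\exp(-(\log|y|-1/(xy))^2)$, whose differential vanishes only on the axes. It has no nonconstant formal first integral, so it is not orbitally linearizable.

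\subsection*{Method}
We first linearize the module generated by the $X_j$. We do this to infinite order along each coordinate subspace of $V$ in turn, ending with $V$ itself. For each subspace there are two possibilities.

If some $Y_\xi$ pushes the subspace into smaller ones, we use the wave operators of Sternberg and Nelson \cite{Ne}. Extending jets along invariant subspaces in this way goes back to \cite{DR,Ch1}.

Otherwise the subspace carries a monomial first integral. This is the new case. In logarithmic coordinates the linearized equation has constant coefficients, and we solve the nonlinear problem by a Newton iteration with smoothing, in the spirit of \cite{Mo}. The obstruction at each step, multiplied by $|\Omega|$, is quadratically small. Condition (N2) allows us to divide by $|\Omega|$ with a fixed polynomial loss, even where $\Omega$ vanishes.

Finally, a Poincar\'e lemma for the linear model turns the coefficients $f_{ij}$ into first integrals. The use of complexified torus actions throughout follows Zung \cite{Z1,Z2}.

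\section{Division and averaging}\label{s2}

Consider a product $B\times U$, with points $(b,u)$. Here $U$ is a real vector space, and $B$ is a finite disjoint union of copies of the product of a torus with an open subset of a Euclidean space. Suppose that $Y_1,\dots,Y_p$ are commuting fields, independent at a generic point, and that each is the sum of a constant field in $b$ and a semisimple linear field in $u$. Write $\cL_j$ for the Lie derivative along $Y_j$, and put $\mathbf Y=Y_1\wedge\dots\wedge Y_p$. We regard vector fields as vector-valued functions, so that the map $\id+w$ makes sense.

A function has \emph{degree} $d$ if it is a homogeneous polynomial of degree $d$ in $u$. A vector field has degree $d\ge-1$ if its $b$-components have degree $d$ and its $u$-components have degree $d+1$. Thus the $Y_j$ have degree $0$.

Fix $N\ge 0$. Let $\cV$ be the finite-dimensional space spanned by the fields of degree at most $N$ that do not depend on $b$. Let $\cT\subset\cV$ consist of the fields $\sum\sigma_kY_k$, with $\sigma_k$ polynomials in $u$ of degree at most $N$. The $\sigma_k$ are determined by the field. The $\cL_j$ commute, act semisimply on $\cV$ and preserve $\cT$. So we can choose a graded invariant complement:
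\[
\cV=\cT\oplus\cQ .
\]
Let $\fh$ be the space of $\xi$ for which $Y_\xi$ has no $b$-component. The next lemma is a variant of the division lemma of \cite{Z1}.

\begin{lemma}\label{div}
If $W\in\cV$ commutes with $Y_\xi$ for all $\xi\in\fh$, and $W\wedge\mathbf Y=0$, then $W\in\cT$.
\end{lemma}

\begin{proof}
The $b$-component of $W$ lies in the span of the constant $b$-components of the $Y_j$. After subtracting an $\fh$-invariant element of $\cT$, we may assume that it vanishes. Then $W=Y_{\sigma(u)}$ with $\sigma$ a rational $\fh$-valued function.

Choose complex coordinates in which $Y_\xi=\sum\nu_k(\xi)z_k\partial_{z_k}$ for $\xi\in\fh$. The $\nu_k$ span $\fh_\C^*$, and each $z_k\nu_k(\sigma)$ is a polynomial. So $\sigma=\sum\sigma_ez^e$ is a Laurent polynomial. By invariance, $\sum_k e_k\nu_k=0$ whenever $\sigma_e\ne0$.

Suppose that $\sigma_e\neq0$ and $e_l<0$. For $k\ne l$ the monomial $z_kz^e$ is not a polynomial, so $\nu_k(\sigma_e)=0$. The relation $\sum e_k\nu_k=0$ then gives $\nu_l(\sigma_e)=0$. Hence $\sigma_e=0$, a contradiction. So $\sigma$ is a polynomial, and its degree is at most $N$.
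\end{proof}

Call $Y_j$ \emph{periodic} in either of two cases: its flow is $2\pi$-periodic (put $\epsilon_j=1$), or it has no $b$-component and has integer eigenvalues (put $\epsilon_j=\sqrt{-1}$). In both cases $e^{t\epsilon_j\cL_j}$ is a $2\pi$-periodic group of substitutions. It acts on complex functions and vector fields that are polynomial in $u$.

Suppose that $Y_1,\dots,Y_m$ are periodic. For $j\le m$ set
\[
P_j=\frac1{2\pi}\int_0^{2\pi}e^{t\epsilon_j\cL_j}dt,\qquad
Q_j=P_1\cdots P_{j-1}\,\frac{\epsilon_j}{2\pi}\int_0^{2\pi}(t-\pi)e^{t\epsilon_j\cL_j}dt,
\]
and put $P=P_1\cdots P_m$. These operators are real. They preserve degrees and the splitting $\cT\oplus\cQ$. They commute with all $\cL_i$ and with derivatives in $b$. In bounded degree they are bounded for the supremum norm of the coefficients. We have $P\cL_j=0$ for $j\le m$, and $P(W\varphi)=(PW)\varphi$ if $P\varphi=\varphi$.

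Integration by parts gives $\sum_{i\le m}Q_i\cL_i=1-P$. Hence, for any family $\eta_1,\dots,\eta_p$ of such functions or fields,
\begin{equation}\label{hom}
\eta_j-P\eta_j-\cL_j\sum_{i\le m}Q_i\eta_i=\sum_{i\le m}Q_i(\cL_i\eta_j-\cL_j\eta_i).
\end{equation}

\section{The linear model and the formal step}\label{s3}

Part (1) of Theorem \ref{A} follows from part (2). Indeed, rectify $r$ independent fields of the system to $\partial/\partial\theta_1,\dots,\partial/\partial\theta_r$. All the data are then independent of $\theta$. They define a system on the product of $\T^r$ with a ball, in which the orbit of $o$ is compact. So we assume from now on that the orbit is compact. In the setting of Theorem \ref{B} the construction below applies with $r=0$ and $\Gamma$ trivial.

\subsection*{Initial forms}
Normalize $F_j(o)=0$. The lowest order term $G_j$ of $F_j$ at $o$ is a polynomial on $V$. By Ziglin's argument \cite{Zi} we may assume that the $G_j$ are independent. To recall it, suppose they are dependent. Take a nonzero weighted homogeneous polynomial $\Pi$ of least weighted degree with $\Pi(G)=0$, and an index $j$ with $\partial_j\Pi\ne0$. Then $\partial_j\Pi(G)\ne0$. Replacing $F_j$ by $\Pi(F)$ multiplies $\Omega$ by $\partial_j\Pi(F)$, and it lowers the nonnegative integer $\operatorname{ord}\Omega-\sum(\deg G_j-1)$. So the process stops.

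\subsection*{The model}
For $\xi\in\fg_0$ let $S_\xi$ be the semisimple part of the action on $V$. It depends linearly on $\xi$. By (N1) the weights span $(\fg_0)_\C^*$. So at a generic point the $S_\xi$ span a space of dimension $p-r$. They annihilate the $G_j$, and $\dim V=(p-r)+q$, so this space is the common kernel of the $dG_j$.

By Lemma \ref{div}, a linear field that commutes with all $S_\xi$ and annihilates all $G_j$ is itself one of the $S_\xi$. This has two consequences. First, the nilpotent parts of the action of $\fg_0$ vanish. Second, consider the real algebraic group of linear maps that commute with the $S_\xi$ and preserve the $G_j$. Its identity component is $\{\exp S_\xi\}$, which is central and has finite index.

The stabilizer $\Lambda\subset\R^p$ of $o$ acts on $V$ through this group, and $\Lambda/\fg_0\cong\mathbb Z^r$. Lift a basis of $\Lambda/\fg_0$ to $\Lambda$. After correcting the lifts by elements of $\fg_0$, each acts on $V$ with finite order. Let $\Lambda_1$ be the lattice they generate, $\R^r$ its span, and $\Lambda_2\subset\Lambda_1$ the kernel of the action on $V$. Put $\T^r=\R^r/\Lambda_2$ and $\Gamma=\Lambda_1/\Lambda_2$. The normal bundle of the orbit, with the linearized action, is then the linear model $(\T^r\times V)/\Gamma$.

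Each monomial of $G_j$, in eigencoordinates, gives an integer relation among the weights. Since the $G_j$ are independent, these relations have rank at least $q$. So the rational span of the weights has dimension exactly $p-r$. It is stable under complex conjugation, so it has a basis consisting of real forms and purely imaginary forms. Passing to the dual basis and rescaling, we obtain
\[
\R^p=\fa\oplus\ft,\qquad \fa\subset\fg_0,\quad \R^r\subset\ft .
\]
Here $\fa$ has a basis of fields with integer eigenvalues, and $\ft$ has a basis of fields with $2\pi$-periodic flows. We change the basis of $\R^p$ freely.

Write $V=\bigoplus_k V_k$, with coordinates $x_k\in V_k=\R$ or $\C$. We can do this so that $Y_\xi$ multiplies $x_k$ by a scalar $\nu_k(\xi)$, and $\Gamma$ multiplies it by scalars of modulus one. The form $\nu_k$ is real on $\fa$ and imaginary on $\ft$.

Choose a tubular neighbourhood and lift the system to $Z=\T^r\times V$. We work with germs along $Z_\emptyset=\T^r\times\{0\}$. In the grading of Section \ref{s2}, with $(b,u)=(\theta,x)$, we have $\Gamma$-invariant fields satisfying
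\begin{equation}\label{set}
X_j=Y_j+(\text{degree}\ge1),\qquad [X_i,X_j]=\sum_kc_{ij}^kX_k,\qquad X_jF_i=0,
\end{equation}
and $F_i=G_i(x)+(\text{higher degree})$. We write $X$ and $Y$ for the columns of fields.

\begin{thm}\label{orb}
In this situation there are a $\Gamma$-equivariant diffeomorphism $h=\id+(\text{degree}\ge1)$ and a $\Gamma$-invariant matrix function $g$, equal to $I$ on $Z_\emptyset$, such that $g\,h^*X=Y$.
\end{thm}

This contains Theorem \ref{B}. Its proof ends in Section \ref{s5}. The hypotheses are preserved when $(X,F)$ is replaced by $(g\,h^*X,F\circ h)$ for any $h,g$ of this kind.

The group $\Gamma$ causes no difficulty. In all the coordinates we use, it acts by affine isometries preserving $Y$. Each correction constructed below either has a prescribed invariant Taylor series, or solves an invariant linear equation, exactly or up to a stated error. We always replace it by its average over $\Gamma$, without further mention.

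\begin{lemma}\label{formal}
There are $h,g$ as above such that $g\,h^*X-Y$ is flat on $Z_\emptyset$.
\end{lemma}

\begin{proof}
Choose a basis in which all $Y_j$ are periodic, so that $m=p$. Suppose that $X_j=Y_j+R_j+(\text{degree}>d)$, where $R_j$ has degree $d\ge1$. Write $R_j=\sum_k\sigma_{jk}Y_k+v_j$, with $v_j$ taking values in $\cQ$.

Since the $Y_k$ are generically independent, \eqref{set} shows that the $c_{ij}^k$ have no terms of degree less than $d$. Hence $\cL_iR_j-\cL_jR_i$ takes values in $\cT$. That is, $\cL_iv_j=\cL_jv_i$.

The term of degree $d+\deg G_i$ in $X_jF_i=0$ shows that $R_jG_i$ lies in the image of $\cL_j$. So $(PR_j)G_i=0$ for all $i$, and therefore $PR_j\wedge\mathbf Y=0$. Lemma \ref{div} gives $Pv_j=0$.

By \eqref{hom}, $v_j=\cL_jw$ with $w=\sum Q_iv_i$. Therefore $(I-\sigma)(\id+w)^*X-Y$ has only terms of degree greater than $d$. Iterate, and apply Borel's lemma.
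\end{proof}

\section{Induction over coordinate subspaces}\label{s4}

For a set $E$ of indices put
\[
Z_E=\{x_k=0\text{ for all }k\notin E\},\qquad D_E=\{x_k=0\text{ for some }k\in E\},\qquad \partial Z_E=Z_E\cap D_E .
\]

\begin{prop}\label{step}
Let $E\neq\emptyset$, and suppose that $X-Y$ is flat on $\partial Z_E$. Then there are $h,g$, with $h-\id$ and $g-I$ flat on $D_E$, such that $g\,h^*X-Y$ is flat on $Z_E$.
\end{prop}

This implies Theorem \ref{orb}. Order the sets $E$ by increasing cardinality, and start with Lemma \ref{formal}. When we reach $E$, the set $\partial Z_E$ is a union of subspaces already treated. Every subspace already treated lies in $D_E$, so flatness on it is preserved. The last subspace is $Z$ itself.

By Stiemke's theorem of the alternative for linear inequalities, one of the following holds.
\begin{itemize}
\item $E$ is \emph{contracting}: some $\xi\in\fa$ has $\nu_k(\xi)\le0$ for all $k\in E$, with at least one strict inequality. In this case put $\alpha_k=1$.
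\item $E$ is \emph{balanced}: there are $\alpha_k\ge1$ with $\sum_{k\in E}\alpha_k\nu_k=0$ on $\fa$.
\end{itemize}
Put $\delta=\prod_{k\in E}|x_k|^{\alpha_k}$. Call a function or field \emph{negligible} on a set if each of its derivatives, including that of order zero, is $O(\delta^N)$ there for every $N$.

Flatness on $D_E$ is the same as negligibility near $Z_\emptyset$. An object that is flat on $\partial Z_E$ is negligible on $Z_E$. Conversely, take a formal series along $Z_E$ with negligible coefficients. Borel's construction, with cutoffs in the normal variables, realizes it as the Taylor series of a function flat on $D_E$.

\begin{proof}[Proof of Proposition \ref{step} for contracting $E$]
Let $\phi^t$ be the flow of $Y_\xi$. For $t\ge0$ and $z\in Z_E$, no coordinate of $\phi^tz$ increases in modulus, and $\delta(\phi^tz)=e^{-\kappa t}\delta(z)$ with $\kappa>0$. The derivatives of $\phi^t$ grow at most exponentially. So if $A$ is flat on $\partial Z_E$, then for all $k$ and $N$
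\begin{equation}\label{decay}
|D^k(A\circ\phi^t)(z)|\le C_{k,N}\,e^{-Nt}\delta(z)^N\qquad(z\in Z_E\text{ near }Z_\emptyset,\ t\ge0).
\end{equation}

Cut off $X_\xi-Y_\xi$ outside a neighbourhood of $Z_\emptyset$, and let $\Phi^t$ be the flow of the resulting $X_\xi$. Each derivative of $\Phi^{-t}$ of positive order is bounded, uniformly in space, by an exponential function of $t$. The maps $h_t=\Phi^{-t}\circ\phi^t$ satisfy
\[
\partial_th_t=-\bigl(D\Phi^{-t}\cdot(X_\xi-Y_\xi)\bigr)\circ\phi^t=Dh_t\cdot Y_\xi-X_\xi\circ h_t .
\]
By the first equality and \eqref{decay}, the Taylor series of $h_t-\id$ along $Z_E$ converges, as $t\to\infty$, to a series with negligible coefficients. Realize it by a map $h$ with $h-\id$ flat on $D_E$. By the second equality, $h^*X_\xi-Y_\xi$ is flat on $Z_E$. Replace $X$ by $h^*X$.

Now $[X_\xi,X]=cX$ for a matrix function $c$. This matrix is flat on $\partial Z_E$, because at any point the Taylor series of the $Y_k$ are linearly independent over the ring of formal series. Solve
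\[
\partial_tg_t=(c\circ\phi^t)\,g_t,\qquad g_0=I .
\]
The identity $g_{t+t'}=(g_t\circ\phi^{t'})g_{t'}$ gives $\partial_tg_t=Y_\xi g_t+g_tc$. By \eqref{decay} and Gronwall's inequality, the Taylor series of $g_t-I$ along $Z_E$ converges to one with negligible coefficients. Realize it by $g$ with $g-I$ flat on $D_E$. Then $Y_\xi g+gc$ is flat on $Z_E$.

Put $R=gX-Y$. It is flat on $\partial Z_E$, and $[Y_\xi,R]$ is flat on $Z_E$. So the Taylor series of $(\phi^t)^*R$ along $Z_E$ does not depend on $t$. By \eqref{decay} it tends to zero. Hence $R$ is flat on $Z_E$.
\end{proof}

\section{The balanced case}\label{s5}

\subsection{Logarithmic coordinates}\label{log}
Now $\delta$ is a first integral of $Y$. Let $\fa_E=\{\xi\in\fa:\nu_k(\xi)=0\text{ for all }k\in E\}$, and choose a complement $\fa'$ in $\fa$. The map $\xi\mapsto(\nu_k(\xi))_{k\in E}$ identifies $\fa'$ with a subspace of $\R^E$.

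For $k\notin E$, extend $\nu_k|_{\fa'}$ to a linear form $\gamma_k(s)$ on $\R^E$. The form $\sum\alpha_is_i$ vanishes on $\fa'$. By adding a multiple of it, we arrange that all coefficients of $\gamma_k$ are at least $1$. On $Z\setminus D_E$ introduce coordinates by
\[
x_k=\pm e^{s_k}\ \text{ or }\ e^{s_k+\sqrt{-1}\,\theta_k}\quad(k\in E),\qquad x_k=e^{\gamma_k(s)}u_k\quad(k\notin E).
\]
Let $b$ consist of the signs, $s$, and all the angles, including those of $\T^r$.

We are again in the setting of Section \ref{s2}. Since $\fa_E$ is a rational subspace, we can choose the basis so that $Y_1,\dots,Y_m$ are periodic and span $\fa_E\oplus\ft$. The remaining fields $Y_{m+1},\dots,Y_p$ span $\fa'$ and are constant fields in $s$. Note that $\fh\subset\fa_E\oplus\ft$.

Fix a large $a_0$ and let
\[
M=\{s_k<-a_0\text{ for all }k\in E,\ |u|<1\}.
\]
On $M$ the map $(b,u)\mapsto(\theta,x)$ has bounded derivatives. Each derivative of its inverse is bounded by a power of $1/\delta$. Also, a point of $M$ lies at distance $O(\min_{k\in E}|x_k|)$ from $\partial Z_E$, and this is bounded by a positive power of $\delta$. So in the new coordinates $X-Y$ is negligible on $M$, and $X$, $F$, $c_{ij}^k$ have bounded derivatives of all orders.

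There are $c_0,d_0>0$ such that every ball $B(z,\rho)\subset M$ satisfies
\begin{equation}\label{loj}
\sup_{B(z,\rho)}|\Omega|\ge c_0\,(\rho\,\delta(z))^{d_0}.
\end{equation}
Indeed, in the original coordinates some derivative of $\Omega$, of a fixed order $d$, is bounded below near $Z_\emptyset$. By Taylor's formula, the supremum of $|\Omega|$ on any small ball of radius $\rho'$ is at least a constant times $(\rho')^d$. The change of coordinates costs only a power of $\delta$.

It suffices to find $h,g$ on $M$ and a number $a$ with the following properties:
\begin{equation}\label{goal}
\begin{gathered}
h-\id\text{ and }g-I\text{ are negligible and vanish for }|u|\ge\tfrac12;\\
g\,h^*X-Y\text{ is flat on }\{u=0,\ s_k\le-a\}.
\end{gathered}
\end{equation}
Extended by $\id$ and $I$, such $h$ and $g$ are smooth near $Z_\emptyset$ in the original coordinates, and they prove Proposition \ref{step}. Here and below, a condition on $s_k$ is imposed for all $k\in E$.

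\subsection{The Newton step}
The number $a\ge a_0+3$ will be chosen later. No constant below depends on it. Let $\|\cdot\|_k$ be the $C^k$ norm on $M$. Call a pair $(h,g)$ \emph{$\lambda$-admissible} if $h-\id$ and $g-I$ are supported in the compact set $\{s_k\le-a_0-1,\ |u|\le\frac12,\ \delta\ge1/\lambda\}$, and
\[
\|h-\id\|_1+\|g-I\|_1\le\tfrac1{10}-\tfrac1\lambda .
\]
Then $h$ is a diffeomorphism of $M$. Put
\[
\Theta_k(h,g,\lambda)=\max\Bigl(1,\ \max_{1\le j\le k}\lambda^{-j}\bigl(\|D^{j+1}h\|_0+\|D^{j+1}g\|_0\bigr)\Bigr).
\]
For a positive integer $\ell$ let $K(\ell)=8\ell+4$. A $\lambda$-admissible pair has \emph{level $\ell$ at scale $\lambda$} if $\Theta_{K(\ell)}(h,g,\lambda)=1$ and
\[
|g\,h^*X-Y|\le\lambda^{-\ell}\quad\text{on }\{s_k\le-a+1/\lambda,\ |u|\le1/\lambda\}.
\]

\begin{lemma}\label{newton}
There are constants $C_0,\ell_0$ and thresholds $\lambda(\ell)$ with the following property. Let $(h,g)$ have level $\ell\ge\ell_0$ at scale $\lambda\ge\lambda(\ell)$, and put $\mu=\lambda^{3/2}$. Then there are a field $w$ and a matrix function $\sigma$ such that the pair
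\[
h'=h\circ(\id+w),\qquad g'=(I-\sigma)\,\bigl(g\circ(\id+w)\bigr)
\]
is $\mu$-admissible, and
\begin{itemize}
\item[(a)] $\|w\|_k+\|\sigma\|_k\le C_{k,\ell}\,\mu^{k+C_0}\lambda^{-\ell}$ for all $k$;
\item[(b)] $\Theta_k(h',g',\mu)\le\max\bigl(1,\ C_{k,\ell}\,\lambda^{-1/2}\,\Theta_k(h,g,\lambda)\bigr)$ for all $k$;
\item[(c)] $|g'\,h'^*X-Y|\le\mu^{-\ell-1}$ on $\{s_k\le-a+1/\mu,\ |u|\le1/\mu\}$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $X,F,\Omega,c_{ij}^k$ denote the data transformed by $(h,g)$. Put
\[
R=X-Y,\qquad \varepsilon=\lambda^{-\ell},\qquad N=4\ell,\qquad U_i=\{s_k\le-a+i/\mu,\ |u|\le i/\mu\}.
\]
Thus $(\lambda/\mu)^N=\varepsilon^2$ and $K(\ell)=2N+4$. We write $A\preceq\eta$ if $|A|\le C_\ell\,\mu^C\eta$, where \emph{the exponent $C$ does not depend on $\ell$}. Constants in $O(\cdot)$ may depend on $\ell$. Estimates hold on $U_9$ unless stated otherwise.

\medskip\noindent\emph{Step 0: truncation.}
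The data $R,F,\Omega,c_{ij}^k$ are obtained from the original data composed with $h$, and from $Dh$, $g$, $Dg$, by sums, products and inversion of matrices close to $I$. So their derivatives of order $k\le K(\ell)$ are $O(\lambda^k)$.

On a ball of radius $1/\mu$ centred in $U_9$ we have $|R|\le\varepsilon$. There $R$ differs from its Taylor polynomial of degree $K(\ell)-1$ by $O(\varepsilon^2)$. Equivalence of norms on polynomials gives
\begin{equation}\label{interp}
|D^kR|\le C_\ell\,\mu^k\varepsilon\qquad(k<K(\ell)).
\end{equation}

Let $J$ denote Taylor expansion in $u$ up to degree $N$, in the grading of Section \ref{s2}. For $A=R,F,c_{ij}^k$, Taylor's formula gives
\begin{equation}\label{trunc}
D^k(A-JA)\preceq\varepsilon^2\qquad(k\le2).
\end{equation}
Call an object \emph{slow} if its derivatives of order $k\le N+1$ are $O(\lambda^k)$ on $U_9$. On a ball of radius $1/\mu$ in $U_9$, a slow object differs from its Taylor polynomial of degree $N$ by $O(\varepsilon^2)$. The form $\Omega$ is slow. So are $JR$ and $PJR$, because the $k$-th derivatives of their coefficients of $u^\beta$ are $O(\lambda^{|\beta|+k})$.

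The substitution $u=u'/\mu$ preserves $Y$, $\cT$ and $\cQ$, and commutes with $P$ and $Q_i$. It turns $|u|\le9/\mu$ into a fixed ball. It changes the size of a tensor by a power of $\mu$ that depends only on the type of the tensor. Consequently $P$, $Q_i$, the projections onto $\cT$ and $\cQ$, and the map $\sum\sigma_kY_k\mapsto\sigma$ all preserve estimates of the form $\preceq\eta$. So does differentiation of polynomials in $u$.

Write
\[
JR_j=\sum_k\sigma^0_{jk}Y_k+v_j,
\]
with $v_j$ taking values in $\cQ$. Then $\sigma^0\preceq\varepsilon$ and $v_j\preceq\varepsilon$.

\medskip\noindent\emph{Step 1: $v$ is almost closed.}
Involutivity reads
\[
\cL_iR_j-\cL_jR_i-\sum_kc_{ij}^kY_k=\sum_kc_{ij}^kR_k-[R_i,R_j].
\]
Since $c$ is bounded, \eqref{interp} and \eqref{trunc} first give $\sum_k(Jc_{ij}^k)Y_k\preceq\varepsilon$. Hence $Jc\preceq\varepsilon$ and $c\preceq\varepsilon$. So the right side is $\preceq\varepsilon^2$. Replace $R$ and $c$ on the left by $JR$ and $Jc$, and project to $\cQ$. We get
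\begin{equation}\label{closed}
\cL_iv_j-\cL_jv_i\preceq\varepsilon^2 .
\end{equation}

\medskip\noindent\emph{Step 2: the obstruction is quadratically small.}
Let $B'=\{b: s_k<-a+8/\mu,\ \delta>1/(4\mu)\}$. We claim that
\begin{equation}\label{obs}
Pv_j\preceq\varepsilon^2\quad\text{over }B',\qquad\text{for }j\le m .
\end{equation}

We have $Y_iF=-R_iF$. So $Y_iF$ and its first derivatives are $\preceq\varepsilon$. By \eqref{trunc} and the identity $1-P=\sum Q_i\cL_i$, the same is true of $F-PJF$. The equation $X_jF=0$ therefore gives
\[
\cL_jJF+(JR_j)(PJF)\preceq\varepsilon^2 .
\]
The left side is a polynomial in $u$ of degree at most $2N$. Apply $P$, which kills the first term because $j\le m$. With $W=PJR_j$ we get $W(PJF)\preceq\varepsilon^2$. Since $W\preceq\varepsilon$, it follows that $WF\preceq\varepsilon^2$.

For any $(p+1)$-form $\beta$ we have $\Omega\wedge\beta=0$, since its degree is $n+1$. Evaluate this identity on $(e_1,\dots,e_q,W,Y_1,\dots,Y_p)$, with arbitrary unit vectors $e_i$. One term is $\Omega(e_1,\dots,e_q)\,\beta(W,Y_1,\dots,Y_p)$. In every other term, $W$ or some $Y_i$ is an argument of $\Omega$. As $dF$ and $Y$ are bounded, we obtain the pointwise estimate
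\begin{equation}\label{prod}
|\Omega|\,|W\wedge\mathbf Y|\le C\bigl(|WF|+|W|\max_i|Y_iF|\bigr)\preceq\varepsilon^2 .
\end{equation}

To remove the factor $|\Omega|$ we use the following fact. For vector-valued polynomials $A_1,A_2$ of degree at most $N$ and any ball,
\[
\sup|A_1|\cdot\sup|A_2|\le C_N\sup\bigl(|A_1|\,|A_2|\bigr).
\]
On the unit ball this follows by compactness, since a product of nonzero polynomials is nonzero. It then holds on every ball by scaling.

Take the ball of radius $1/\mu$ about $z=(b,0)$, with $b\in B'$. Let $A_1,A_2$ be the Taylor polynomials of degree $N$ at $z$, in all variables, of $\Omega$ and $W\wedge\mathbf Y$. Both objects are slow, so \eqref{prod} gives $\sup(|A_1||A_2|)\preceq\varepsilon^2$.

The image of our ball under $h$ contains $B(h(z),1/(2\mu))$, and $\delta(h(z))$ is comparable to $\delta(z)$. By \eqref{loj}, the supremum of $|\Omega|$ on our ball is at least $c_1\mu^{-2d_0}$, with $c_1>0$ fixed. If $\ell_0$ and $\lambda(\ell)$ are large, the Taylor error $O(\varepsilon^2)$ is at most half of this. Then $\sup|A_1|\ge\frac12c_1\mu^{-2d_0}$. Hence $A_2\preceq\varepsilon^2$, and so $W\wedge\mathbf Y\preceq\varepsilon^2$ on the ball.

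Finally, $W\wedge\mathbf Y=Pv_j\wedge\mathbf Y$, and $(Pv_j)(b)$ lies in the $\fh$-invariant part of $\cQ$. By Lemma \ref{div}, the wedge product with $\mathbf Y$ is injective on this finite-dimensional space. In the variable $u'$ it therefore has a left inverse whose norm depends only on $\ell$. This proves \eqref{obs}.

\medskip\noindent\emph{Step 3: the linearized equation.}
By \eqref{hom} and \eqref{closed}, the field $w_1=\sum_{i\le m}Q_iv_i$ satisfies $v_j-Pv_j-\cL_jw_1\preceq\varepsilon^2$ for all $j$.

It remains to remove $Pv_j$ for $j>m$. The slices of $B'$ parallel to $\fa'$ are convex and have diameter $O(\log\mu)$. Let $\pi(b)$ be the barycentre of the slice through $b$, and write $b-\pi(b)=\sum_{j>m}\tau_j(b)Y_j$. The $\tau_j$ depend only on $s$. Put
\begin{equation}\label{radial}
w_2(b)=\int_0^1\sum_{j>m}\tau_j(b)\,(Pv_j)(b_t)\,dt,\qquad b_t=\pi(b)+t(b-\pi(b)).
\end{equation}
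This field is measurable, and it is smooth along the slices, in the angles and in $u$. For $i\le m$ we have $\cL_iw_2=0$. For $i>m$ the usual proof of the Poincar\'e lemma gives
\[
\cL_iw_2-Pv_i=\int_0^1t\sum_{j>m}\tau_j(b)\,\bigl(P(\cL_iv_j-\cL_jv_i)\bigr)(b_t)\,dt\preceq\varepsilon^2 .
\]
Let $w^0=w_1+w_2$. Together with \eqref{obs}, these estimates show that over $B'$, for all $j$,
\[
w^0\preceq\varepsilon,\qquad JR_j-\cL_jw^0-\sum_k\sigma^0_{jk}Y_k\preceq\varepsilon^2 .
\]

\medskip\noindent\emph{Step 4: smoothing and cutting off.}
Fix a smooth kernel supported in the unit ball, with integral $1$ and with vanishing moments of orders $1,\dots,N$. Let $S$ be convolution in $b$ with this kernel at scale $1/\mu$. It commutes with the $\cL_j$. Since $JR$ is slow, $SJR-JR\preceq\varepsilon^2$ on $U_3$.

Let $\chi_1$ be a fixed smooth function of $\mu\delta$, equal to $0$ for $\delta\le1/\mu$ and to $1$ for $\delta\ge2/\mu$. It is a first integral of $Y$. Let $\chi_2$ be equal to $1$ on $U_2$ and supported in $U_3$, with $k$-th derivatives $O(\mu^k)$. Set
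\[
w=\chi_1\chi_2\,Sw^0,\qquad\sigma=\chi_1\chi_2\,S\sigma^0 .
\]
For large $\mu$ these use only values over $B'$. They are smooth and satisfy (a). On $U_2$ we have
\begin{equation}\label{lin}
R_j-\cL_jw-\sum_k\sigma_{jk}Y_k\preceq\varepsilon^2 .
\end{equation}
Indeed, the only term not yet estimated is $(1-\chi_1)R_j$. It is supported where $\delta\le2/\mu<1/\lambda$. There $(h,g)=(\id,I)$, so $R$ is the original negligible error, which is $O(\mu^{-2\ell})$.

\medskip\noindent\emph{Step 5: the new pair.}
For $\ell_0$ large, (a) gives $\|w\|_k+\|\sigma\|_k\le C_{k,\ell}\,\mu^{k-3}$. The new column of fields is $(I-\sigma)(\id+w)^*X$, where
\[
(\id+w)^*X_j=(I+Dw)^{-1}\,X_j\circ(\id+w).
\]
The field $Y_j$ is affine, and $\cL_jw=Dw\cdot Y_j-DY_j\cdot w$. So on $U_1$ the new error equals the left side of \eqref{lin}, up to terms bounded by products of two of $R$, $DR$, $w$, $Dw$, $\sigma$. It is therefore at most
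\[
C_\ell\,\mu^C\varepsilon^2=C_\ell\,\mu^{C-4\ell/3}.
\]
Since $C$ does not depend on $\ell$, this gives (c) for $\ell_0$ and $\lambda(\ell)$ large.

Next, $\|h'-h\|_1+\|g'-g\|_1=O(\lambda\mu^{-2})=O(\lambda^{-2})$. This is at most $1/\lambda-1/\mu$ for large $\lambda$. The support condition is clear, so $(h',g')$ is $\mu$-admissible.

For (b), let $1\le j\le k$, write $\Theta_k=\Theta_k(h,g,\lambda)$, and expand $D^{j+1}h'$ by the chain rule. The term containing $Dh$ is $O(\mu^{j-2})$. A term containing $D^ih$ with $i\ge2$ is $O(\Theta_k\lambda^{i-1}\mu^{j+1-i})$. So
\[
\|D^{j+1}h'\|_0\le C_{k,\ell}\,\Theta_k\,\lambda\mu^{j-1}.
\]
The same bound holds for $g'$, since the additional terms containing a derivative of $\sigma$ are $O(\Theta_k\mu^{j-2})$. As $\lambda/\mu=\lambda^{-1/2}$, this is (b).
\end{proof}

\subsection{Convergence}
Enlarge the thresholds so that $\lambda(\ell)^{1/2}$ exceeds $10$, the constant in \eqref{interp}, and the constants $C_{k,\ell}$ for $k\le K(\ell)$. Put $\lambda_0=\lambda(\ell_0)$ and $\lambda_{i+1}=\lambda_i^{3/2}$. Since $X-Y$ is negligible, we can choose $a$ so large that $(h_0,g_0)=(\id,I)$ has level $\ell_0$ at scale $\lambda_0$.

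Suppose that $(h_i,g_i)$ has level $\ell_i$ at scale $\lambda_i\ge\lambda(\ell_i)$. Apply Lemma \ref{newton} to get $w_i,\sigma_i$ and $(h_{i+1},g_{i+1})$. By (b) and (c), the new pair has level $\ell_i$ at scale $\lambda_{i+1}$. If it also has level $\ell_i+1$ and $\lambda_{i+1}\ge\lambda(\ell_i+1)$, put $\ell_{i+1}=\ell_i+1$. Otherwise put $\ell_{i+1}=\ell_i$.

We have $\ell_i\to\infty$. Indeed, if $\ell_i=\ell$ for all large $i$, then (b) forces $\Theta_{K(\ell+1)}(h_i,g_i,\lambda_i)=1$ for large $i$. By (c) the level would then be raised.

Fix $k$. By (a), $\|w_i\|_k+\|\sigma_i\|_k$ tends to zero faster than any power of $1/\lambda_{i+1}$. The same holds for
\[
\|h_{i+1}-h_i\|_k+\|g_{i+1}-g_i\|_k ,
\]
because $\Theta_k(h_i,g_i,\lambda_i)=1$ for large $i$. These differences are supported where $\delta\ge1/\lambda_{i+1}$. So they are summable in every seminorm $\sup\delta^{-N}|D^k\cdot|$. The limits $h,g$ are therefore smooth, and $h-\id$ and $g-I$ are negligible.

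By \eqref{interp}, on $\{u=0,\ s_k\le-a\}$ we have, for each $j$ and all large $i$,
\[
|D^j(g_i\,h_i^*X-Y)|\le\lambda_{i+1}^{j+1}\lambda_i^{-\ell_i}.
\]
The right side tends to zero. So $g\,h^*X-Y$ is flat on this set. This proves \eqref{goal}, and with it Proposition \ref{step}, Theorem \ref{orb} and Theorem \ref{B}. \qed

\section{A Poincar\'e lemma for the linear model}

For the linear Hamiltonian systems of Williamson, the next statement is the singular Poincar\'e lemma of Miranda and V\~u Ng\d{o}c \cite{MV}. We need it for all the models of Section \ref{s3}.

\begin{prop}\label{poinc}
Let $\eta_1,\dots,\eta_p$ be germs of smooth functions along $Z_\emptyset$ with $Y_i\eta_j=Y_j\eta_i$. Then $\eta_j=\bar\eta_j+Y_j\varphi$, where $\varphi$ is smooth and the $\bar\eta_j$ are smooth first integrals of $Y$.
\end{prop}

\begin{proof}
We use the induction of Section \ref{s4}. Assume that $\eta$ is flat on $\partial Z_E$. We find $\bar\eta$ and $\varphi$, flat on $D_E$, such that each $\eta_j-\bar\eta_j-Y_j\varphi$ is flat on $Z_E$. The set $E=\emptyset$ counts as balanced, with $\delta=1$, $u=x$, $m=p$ and $D_E=\emptyset$.

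\medskip\noindent\emph{Contracting $E$.}
Put $\eta_\xi=\sum\xi_j\eta_j$. By \eqref{decay}, the integral $-\int_0^\infty\eta_\xi\circ\phi^t\,dt$ defines a Taylor series along $Z_E$ with negligible coefficients. Realize it by $\varphi$, and subtract $Y_j\varphi$ from $\eta_j$. Then $\eta_\xi$ is flat on $Z_E$, and hence so is $Y_\xi\eta_j=Y_j\eta_\xi$. So the Taylor series of $\eta_j\circ\phi^t$ along $Z_E$ does not depend on $t$. By \eqref{decay} it is zero.

\medskip\noindent\emph{Balanced $E$.}
Use the coordinates of \S\ref{log}. Let $\eta_j^d$ be the term of degree $d$ in the Taylor series of $\eta_j$ in $u$. Its coefficients are negligible. By \eqref{hom},
\[
\eta^d_j=P\eta_j^d+\cL_j\sum_{i\le m}Q_i\eta^d_i .
\]
For $j\le m$ the function $P\eta_j^d$ is a first integral, since $\cL_iP\eta_j^d=P\cL_j\eta_i^d=0$ for all $i$.

For $j>m$ we use formula \eqref{radial} on the convex domain $\{s_k<-a_0\}$, with $\eta_j^d$ in place of $v_j$. On its slices $\delta$ is constant and $|s_k|\le|\log\delta|$. To obtain a smooth result, replace the barycentre map $\pi$ by its convolution in $s$ with an even smooth probability density supported in the unit ball. On $\{s_k<-a_0-1\}$ the new $\pi$ is constant on slices. Its value $\pi(b)$ lies in the slice of the larger domain through $b$. Its derivatives are $O(|\log\delta|)$. So the formula gives a function of degree $d$ with negligible coefficients. Its derivative along $Y_j$ is $P\eta^d_j$ for $j>m$, and $0$ for $j\le m$.

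This solves the problem in formal series along $Z_E$, and Borel's lemma gives $\varphi$. It remains to realize a series $\sum_dA_d(b,u)$ of first integrals, with negligible coefficients, by a true first integral.

Consider the monomials in the complex eigencoordinates of $u$ that are annihilated by $\fa_E$. By Gordan's lemma they form a finitely generated monoid. Let $\zeta(u)$ be the vector of its nonconstant generators. Then $|\zeta(u)|^2$ is a first integral, because $\fa'$ does not move $u$ and $\ft$ acts by rotations. Write $A_d=\tilde A_d(b,\zeta(u))$. Here $\tilde A_d$ is a polynomial in $\zeta$ with negligible coefficients, whose order of vanishing at $\zeta=0$ tends to infinity with $d$.

Let $\chi$ be a compactly supported cutoff equal to $1$ near $0$. If $\rho_d\to0$ fast enough, the Borel sum
\[
\sum_d\chi(|\zeta|^2/\rho_d)\,\tilde A_d(b,\zeta)
\]
converges in every seminorm $\sup\delta^{-N}|D^k\cdot|$. Substitute $\zeta=\zeta(u)$. Each term becomes a real first integral. In the original coordinates, every derivative of $b$ and of $\zeta(u)$ is bounded by a power of $1/\delta$ near $Z_\emptyset$. So the sum extends to a smooth first integral, flat on $D_E$, with the required Taylor series.
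\end{proof}

\section{Proofs of Theorem \ref{A} and the corollaries}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{orb} we may assume that $Y_j=\sum_kg_{jk}X_k$, with $g=I$ on $Z_\emptyset$. Both families commute, and the $X_k$ are generically independent. So $Y_ig_{jk}=Y_jg_{ik}$. Proposition \ref{poinc}, followed by averaging over $\Gamma$, gives
\[
g_{jk}=\bar g_{jk}+Y_j\varphi_k,
\]
with $\bar g$ a matrix of first integrals. On $Z_\emptyset$ the matrix $\bar g$ is constant, and averaging over $\T^r$ shows that it equals $I$. So $\varphi$ is constant on $Z_\emptyset$, and we may assume that it vanishes there.

Let $\Phi_\xi$ be the time-one map of $X_\xi$, and put $\Psi(z)=\Phi_{-\varphi(z)}(z)$. This map is $\Gamma$-equivariant and fixes $Z_\emptyset$ pointwise. Along $Z_\emptyset$ its differential is $I-\sum X_k\otimes d\varphi_k$, which is unipotent. So $\Psi$ is a diffeomorphism near $Z_\emptyset$. Each $\Phi_\xi$ preserves the $X_k$, and therefore
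\[
D\Psi\cdot Y_j=\sum_k(g_{jk}-Y_j\varphi_k)\,X_k\circ\Psi=\sum_k\bar g_{jk}\,X_k\circ\Psi .
\]
Thus $\Psi^*X=\bar g^{-1}Y$. Passing to the quotient by $\Gamma$ gives \eqref{nf}.
\end{proof}

When $r=0$, all the changes of coordinates we have made are tangent to the identity at $o$.

\begin{proof}[Proof of Corollary \ref{Cr}]
Treat the parameters $t\in\R^d$ as additional variables and additional first integrals. The extended system satisfies (N1) and (N2) at $(o,0)$, so Theorem \ref{A} applies to it. In its model, the $t_i$ are $\Gamma$-invariant first integrals with independent linear parts. By semisimplicity, the normal space splits as $V\oplus\R^d$, where $V$ is the kernel of these linear parts and the action on $\R^d$ is trivial. Replace the linear coordinates on $\R^d$ by the functions $t_i$. This change preserves $Y$ and commutes with $\Gamma$. Now restrict to the level sets of $t$.
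\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
We pass from smooth to symplectic linearization by Moser's path method, as in \cite{El,Mi}. Apply Theorem \ref{A} to the Hamiltonian fields $X_j$ of the $H_j$, with $F_j=H_j$. In the resulting coordinates let $\omega_0$ be the constant form $\omega(0)$. Then
\[
\iota_{Y_j}\omega_0=-dG_j,\qquad\iota_{Y_j}\omega=-\sum_k(f^{-1})_{jk}\,dH_k .
\]
The forms $\omega_t=\omega_0+t(\omega-\omega_0)$, $0\le t\le1$, are symplectic near $0$. By the displayed formulas, $\omega_t(Y_i,Y_j)=0$, and each $\iota_{Y_j}\omega_t$ is invariant under all $Y_k$.

Write $\omega-\omega_0=d\alpha$ with $\alpha=O(|x|^2)$. Since $d\alpha(Y_i,Y_j)=0$, Proposition \ref{poinc} gives $\alpha(Y_j)=\bar\eta_j+Y_j\varphi$. A Cartan subalgebra has no nonzero invariant linear form, so comparing linear terms gives $d\varphi(0)=0$. Replace $\alpha$ by $\alpha-d\varphi$. Then $\alpha(0)=0$, and the $\alpha(Y_j)$ are first integrals.

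Define $W_t$ by $\iota_{W_t}\omega_t=-\alpha$. It vanishes at $0$. So its flow $\psi_t$ exists near $0$ for $0\le t\le1$, and $\psi_1^*\omega=\omega_0$. Differentiating $(\iota_{Y_j}\omega_t)(W_t)=\alpha(Y_j)$ along $Y_k$ gives
\[
\omega_t(Y_j,[Y_k,W_t])=0 .
\]
Where the $Y_j$ are independent they span a Lagrangian subspace, so $[Y_k,W_t]$ lies in their span. By continuity, $[Y_k,W_t]$ annihilates all the $G_j$ everywhere.

The analytic fields annihilating all $G_j$ are generated by the $Y_j$, also in the presence of the parameter $t$. Indeed, over $\C$ we may take $G_j=x_jy_j$, and the solutions of $y_jA_j+x_jB_j=0$ are the multiples of $(A_j,B_j)=(x_j,-y_j)$. By Malgrange's theorem \cite[Ch.~VI]{Ma}, the ring of smooth germs is flat over the ring of real analytic germs. So the same generators serve for smooth fields. With a partition of unity in $t$ we get
\[
[W_t,Y_k]=\sum_jb_{kj}(t,x)Y_j,
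\]
with $b$ smooth.

The column $\psi_t^*Y$ therefore solves the linear equation $\partial_t\psi_t^*Y=b(t,\psi_t)\,\psi_t^*Y$. Hence $\psi_1^*Y$ is an invertible matrix times $Y$. The functions $H_i\circ\psi_1$ are annihilated by $\psi_1^*Y$, and so by $Y$. That is, $\{H_i\circ\psi_1,G_j\}=0$ for the form $\omega_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ch1} M. Chaperon, \emph{A forgotten theorem on $\mathbf Z^k\times\mathbf R^m$-action germs and related questions}, Regul. Chaotic Dyn. 18 (2013), 742--773.

\bibitem{Ch2} M. Chaperon, \emph{Normalisation of the smooth focus-focus: a simple proof}, with an appendix by K. Jiang, Acta Math. Vietnam. 38 (2013).

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vey, \emph{Le lemme de Morse isochore}, Topology 18 (1979), 283--293.

\bibitem{DR} F. Dumortier and R. Roussarie, \emph{Smooth linearization of germs of $\R^2$-actions and holomorphic vector fields}, Ann. Inst. Fourier 30 (1980), no.~1, 31--64.

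\bibitem{El} L. H. Eliasson, \emph{Hamiltonian systems with Poisson commuting integrals}, thesis, Stockholm, 1984; \emph{Normal forms for Hamiltonian systems with Poisson commuting integrals: elliptic case}, Comment. Math. Helv. 65 (1990), 4--35.

\bibitem{Ji} K. Jiang, \emph{Local normal forms of smooth weakly hyperbolic integrable systems}, Regul. Chaotic Dyn. 21 (2016), 18--23.

\bibitem{KO} E. A. Kudryavtseva and A. A. Oshemkov, \emph{Structurally stable non-degenerate singularities of integrable systems}, arXiv:2112.00130.

\bibitem{Ma} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{Mi} E. Miranda, \emph{On symplectic linearization of singular Lagrangian foliations}, thesis, Universitat de Barcelona, 2003.

\bibitem{MV} E. Miranda and S. V\~u Ng\d{o}c, \emph{A singular Poincar\'e lemma}, Int. Math. Res. Not. (2005); arXiv:math/0405430.

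\bibitem{MZ} E. Miranda and N. T. Zung, \emph{Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004); arXiv:math/0302287.

\bibitem{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I, II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem{Ne} E. Nelson, \emph{Topics in dynamics I: Flows}, Princeton University Press, 1969.

\bibitem{VW} S. V\~u Ng\d{o}c and C. Wacheux, \emph{Smooth normal forms for integrable Hamiltonian systems near a focus-focus singularity}, arXiv:1103.3282.

\bibitem{Zi} S. L. Ziglin, \emph{Branching of solutions and non-existence of first integrals in Hamiltonian mechanics}, Funct. Anal. Appl. 16 (1982), 181--189.

\bibitem{Z1} N. T. Zung, \emph{Nondegenerate singularities of integrable dynamical systems}, Ergodic Theory Dynam. Systems 35 (2015); arXiv:1108.3551.

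\bibitem{Z2} N. T. Zung, \emph{Geometry of integrable non-Hamiltonian systems}, arXiv:1407.4494.

\bibitem{Z3} N. T. Zung, \emph{Orbital linearization of smooth completely integrable vector fields}, SIGMA 13 (2017), 093; arXiv:1204.5701.

\end{thebibliography}
\end{document}
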